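\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lem}[prop]{Lemma}
\newtheorem{defn}[prop]{Definition}
\newtheorem*{Thm}{Theorem}
\newtheorem*{Cor}{Corollary}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ep}{\varepsilon}
\DeclareMathOperator{\sign}{sign}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\conv}{conv}

\begin{document}
\title[The sharp grid condition for threshold dynamics]
{The sharp grid condition for threshold dynamics approximations to
motion by mean curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider threshold dynamics with time step $h$ on the grid $\ep\Z^N$,
$N\geq2$. The kernel may be, among others, a Gaussian, the discrete heat
kernel, the characteristic function of a ball or a fractional heat kernel of
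order $\alpha\in(1,2)$. We prove that the scheme converges to motion by mean
curvature, for all initial fronts and past singularities, if and only if
$\ep=o(h^{3/4})$. The customary requirement $\ep=o(h)$ is therefore not needed.
We also prove that all fronts are pinned if and only if
$\ep/h^{(N+1)/(2N)}\to\infty$.
\end{abstract}

\maketitle

\section*{Introduction}

This paper determines how fine a grid has to be for threshold dynamics, computed
on that grid, to approximate motion by mean curvature. A front is supposed to
advance by a distance of order $h$ in a time step of length $h$. Ever since the
algorithm was introduced, the rule has been that the mesh size $\ep$ must be
smaller than this distance, since otherwise the front gets stuck. We show that
the true threshold is $\ep\sim h^{3/4}$. The scheme finds the correct, isotropic
motion even when the front advances, on average, by a vanishing fraction of a
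cell per step.

The scheme is the following. Let $N\geq2$, let $h$ run through a sequence
tending to $0$, and let $\Lambda=\ep\Z^N$ with $\ep=\ep(h)$. We always assume
that the kernel, whose width is $\sqrt h$, is resolved by the grid, that is,
\begin{equation}\label{resolved}
\ep/\sqrt h\to0 .
\end{equation}
Given a bounded, uniformly continuous $g:\R^N\to\R$, we set, for $x\in\Lambda$
and $n\geq0$,
\begin{equation}\label{scheme}
u_h(x,0)=\sign g(x),\qquad
u_h(x,(n+1)h)=\sign\Big(\sum_{y\in\Lambda}w_h(y)\,u_h(x+y,nh)\Big),
\end{equation}
with $\sign=1$ on $(0,\infty)$ and $\sign=-1$ on $(-\infty,0]$.

The weights $w_h$ approximate a radial kernel $J$. We assume that $J(0)>0$, that
$J$ is continuous off finitely many spheres $\{|x|=r_i\}$, $r_i>0$, and that,
for some $\alpha>1$ and $C_0>0$,
\begin{equation}\label{kernel}
\begin{cases}
0\leq J(x)\leq C_0(1+|x|)^{-N-\alpha},\\[3pt]
0\leq w_h(y)=w_h(-y)\leq C_0(1+|y|/\sqrt h)^{-N-\alpha},\\[3pt]
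\sup_{y\in\Lambda}|w_h(y)-J(y/\sqrt h)|\to0\quad\text{as }h\to0 .
\end{cases}
\end{equation}
For example, $w_h(y)=J(y/\sqrt h)$ is admissible when $J$ is a Gaussian, the
characteristic function of a ball, or the fractional heat kernel of order
$\alpha\in(1,2)$. So is the heat kernel of the finite difference Laplacian; see
Section~1.

The expected limit is described by the viscosity solution $u$ of the level set
equation
\begin{equation}\label{pde}
u_t=C_J\tr\big[(I-\widehat{Du}\otimes\widehat{Du})D^2u\big]
\ \text{ in }\R^N\times(0,\infty),\qquad u(\cdot,0)=g,
\end{equation}
where $\hat p=p/|p|$ and
\begin{equation}\label{CJ}
C_J=\Big(2\int_{\R^{N-1}}J(z',0)\,dz'\Big)^{-1}\int_{\R^{N-1}}z_1^2J(z',0)\,dz' .
\end{equation}
The constant is finite because $\alpha>1$, and equals $1$ for the heat kernel.
We denote by $\overline u(x,t)$ and $\underline u(x,t)$ the upper and lower
limits of $u_h(y,nh)$ as $h\to0$, $\Lambda\ni y\to x$ and $nh\to t$. We say that
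the scheme \emph{converges to motion by mean curvature} if, for every $g$,
\begin{equation}\label{conv}
\underline u=1\ \text{ in }\{u>0\}\qquad\text{and}\qquad
\overline u=-1\ \text{ in }\{u<0\}.
\end{equation}
We say that it is \emph{pinned} if, for every $g$, \eqref{conv} holds with $g(x)$
in place of $u(x,t)$.

Our main result is:

\begin{Thm}
Assume \eqref{resolved} and \eqref{kernel}.

\noindent{\rm(i)} The scheme \eqref{scheme} converges to motion by mean
curvature if and only if $\ep/h^{3/4}\to0$.

\noindent{\rm(ii)} It is pinned if and only if $\ep/h^{(N+1)/(2N)}\to\infty$.
\end{Thm}

In the plane the two exponents agree, and discs already show that the condition
in (i) is necessary. For $N\geq3$ the necessity comes from cylinders over planar
discs. In the range $h^{3/4}\ll\ep\ll h^{(N+1)/(2N)}$ these cylinders do not
move, while every bounded set disappears in finite time
(Propositions~\ref{pin} and~\ref{ext}). We do not identify the limiting motion of
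bounded fronts in this range, nor the limits at the two critical scales.

If $J$ is the characteristic function of the closed unit ball, the scheme is the
majority vote among the grid points at distance at most $\rho=\sqrt h/\ep$ cells.
Applied to all the level sets of a function, it is the median filter
\[
U_h(\cdot,0)=g,\qquad
U_h(x,(n+1)h)=\operatorname{median}\{U_h(y,nh):y\in\Lambda,\ |y-x|\leq\rho\ep\}.
\]
In this case $C_J=1/(2N+2)$, and we obtain:

\begin{Cor}
{\rm(i)} Let $\rho\to\infty$ and $h=\rho^2\ep^2\to0$. Then $U_h\to u$ locally
uniformly, for every $g$, if and only if $\ep\rho^3\to\infty$.

\noindent{\rm(ii)} For large $\rho$, the least diameter of a finite subset of
$\Z^N$ which survives forever under the majority vote of range $\rho$ lies
between $c\rho^{N+1}$ and $C\rho^{N+1}$, where $c,C>0$ depend only on $N$.
\end{Cor}

Our starting point is the work of Caffarelli and Souganidis \cite{CS} on
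threshold dynamics in $\R^N$ with kernels of power decay, which follows the
framework of Barles and Souganidis \cite{BS} and Barles and Georgelin \cite{BG}.
The idea we take from \cite{CS} is that, by the symmetry of the kernel, only the
thin region between the front and its tangent plane counts. For $\alpha>1$ the
far part of this region is negligible, and the near part, suitably rescaled,
gives the velocity. We show that the estimate of the far part survives on any
grid and for every normal, provided it is measured against the number of grid
points in the near part and not against its volume.

The near part is a slab of width $\sqrt h$ and thickness $h$. Unless $\ep=o(h)$,
the grid points are badly distributed in it when the normal is close to a
rational direction of small height, and the usual consistency argument breaks
down. We call such normals resonant. When $\ep\gg h$ they become dense as
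$h\to0$. The main observation is that, if $\ep=o(h^{3/4})$, they lie in balls
whose mutual distances are much larger than their radii. This leaves room to
modify a test function near each of the balls, either by a crease, which jumps
over the resonant normals, or by flattening, which makes them harmless.

This is a perturbed test function argument in the sense of Evans \cite{E1}. The
idea of adapting test functions to exceptional normals goes back to Ohnuma and
Sato \cite{OS}, Gurtin, Soner and Souganidis \cite{GSS} and Ishii \cite{I}, and
rational normals play an exceptional role in the homogenization result of Morfe
\cite{M}. In those works the exceptional set is fixed. Here it depends on $h$,
and its geometry determines the exponent.

Threshold dynamics is due to Merriman, Bence and Osher \cite{MBO}, who also
stated the requirement that the front move by at least one cell per step; see the
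discussion in van Gennip, Guillen, Osting and Bertozzi \cite{GGOB}, where pinning
is studied on general graphs. Convergence without spatial discretization was
proved by Evans \cite{E2} and in \cite{BG}, and for other kernels by Ishii, Pires
and Souganidis \cite{IPS} and in \cite{CS}.

The closest earlier work is that of Misiats and Yip \cite{MY} on the planar
scheme with the discrete heat kernel. They obtained motion by curvature for
$\ep\ll h$, and described an anisotropic velocity for $\ep\sim h$ and complete
pinning for $\ep\gg h$. Such effects are present in a single step near a rational
normal. The Theorem shows, however, that they do not describe the limit of the
fronts as long as $\ep=o(h^{3/4})$. For minimizing movements of nearest neighbor
energies the critical scale is indeed $\ep\sim h$, as shown by Braides, Gelli and
Novaga \cite{BGN}. Ruuth \cite{R}, Esedo\=glu, Ruuth and Tsai \cite{ERT}, and
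Chambolle, De Gennaro and Morini \cite{CDM} avoid pinning by changing the
algorithm so that it keeps subgrid information. Random point clouds are treated
by Laux and Lelmi \cite{LL} and Ullrich and Laux \cite{UL}. Finally, the scale
$h=\ep^{2N/(N+1)}$ in (ii) is also the time scale of the convex hull peeling of
the grid; see Har-Peled and Lidick\'y \cite{HL} and Yan \cite{Y}.

Section~1 collects the notation and the results we quote. In Section~2 we reduce
the sufficiency in (i) to a consistency statement, which is proved in Section~3.
The rest of the Theorem and the Corollary are proved in Section~4.

\section{Preliminaries}

We use the following form of the definition of viscosity subsolutions. Its
equivalence with the usual one is proved in \cite{BG}.

\begin{defn}\label{def}
A bounded upper semicontinuous function $v$ is a subsolution of the equation in
\eqref{pde} if, for every smooth $\phi$ and at every local maximum point of
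$v-\phi$ in $\R^N\times(0,\infty)$,
\[
\phi_t\leq C_J\tr\big[(I-\widehat{D\phi}\otimes\widehat{D\phi})D^2\phi\big]
\ \text{ if }D\phi\neq0,\qquad
\phi_t\leq0\ \text{ if }D\phi=0\text{ and }D^2\phi=0 .
\]
\end{defn}

The problem \eqref{pde} has a unique bounded, uniformly continuous solution $u$,
and $-u$ is the solution with datum $-g$. The next fact is a standard consequence
of the comparison principle; see \cite{GGIS} and \cite{BSS}.

\begin{prop}\label{comp}
Let $v:\R^N\times[0,\infty)\to\{-1,1\}$ be upper semicontinuous and a
subsolution. If $v(\cdot,0)=-1$ in $\{g<0\}$, then $v=-1$ in $\{u<0\}$.
\end{prop}

From the geometry of numbers we need only the classical transference theorem;
see, for example, Banaszczyk \cite{Ba}. The dual of a lattice $\Gamma\subset\R^N$
of full rank is $\Gamma^*=\{\xi:\xi\cdot z\in\Z\text{ for all }z\in\Gamma\}$.

\begin{prop}\label{transf}
If all nonzero vectors of $\Gamma^*$ have length at least $M$, then every point
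of $\R^N$ is within distance $C(N)/M$ of $\Gamma$.
\end{prop}

Throughout the paper $h$ is small and
\[
\rho=\sqrt h/\ep,\qquad \delta=h/\ep
\]
are the width of the kernel and the order of the displacement in one step, both
measured in cells. Thus $\rho\to\infty$, $\delta\leq\rho$, and
\begin{equation}\label{param}
\delta\rho=(h^{3/4}/\ep)^2,\qquad \delta\rho^{N-1}=(h^{(N+1)/(2N)}/\ep)^N .
\end{equation}
Dilating space by $\lambda$ and time by $\lambda^2$ turns the scheme into one with
parameters $(\lambda\ep,\lambda^2h)$. This leaves $\rho$ and the numbers
$w_h(\ep k)$, $k\in\Z^N$, unchanged, hence preserves \eqref{resolved} and
\eqref{kernel}, and it multiplies $\delta$ by $\lambda$.

Unless stated otherwise, $c$ and $C$ are positive constants depending only on
$N$, $\alpha$, $C_0$ and $J$. We fix $c_0\in(0,1/4]$ such that, for small $h$,
\begin{equation}\label{lower}
w_h(y)\geq c_0\quad\text{if }y\in\Lambda\text{ and }|y|\leq3c_0\sqrt h .
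\end{equation}
The only property of the iteration that we use is
\begin{equation}\label{rule}
u_h(x,(n+1)h)\sum_{y\in\Lambda}w_h(y)u_h(x+y,nh)\geq0 .
\end{equation}
It is shared by $-u_h$, and it does not depend on how ties are broken.

Finally, the heat kernel at time $h$ of the $(2N+1)$-point Laplacian on $\Lambda$
is a positive multiple of
\[
w_h(y)=\int_{[-\pi\rho,\pi\rho]^N}e^{i\xi\cdot y/\sqrt h}
\exp\Big(-2\rho^2\sum_{j=1}^N(1-\cos(\xi_j/\rho))\Big)\,d\xi .
\]
The second factor is periodic and tends to $e^{-|\xi|^2}$. On the cube, this factor
and each of its derivatives are bounded by a Gaussian, uniformly in $\rho\geq1$.
Dominated convergence and integration by parts give \eqref{kernel}, with $J$ a
multiple of $e^{-|x|^2/4}$.

\section{The convergence}

The sufficiency in part (i) of the Theorem rests on two propositions. The first
needs no restriction on the grid beyond \eqref{resolved}.

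\begin{prop}\label{balls}
There is $c_1>0$ such that, for every $r>0$ and all $h$ small enough depending on
$r$, the following holds. If $u_h(\cdot,nh)$ is constant in $B_r(x_0)\cap\Lambda$,
then $u_h(\cdot,mh)$ equals the same constant in $B_{r/2}(x_0)\cap\Lambda$ for
$0\leq(m-n)h\leq c_1r^2$.
\end{prop}

\begin{prop}\label{sub}
If $\delta\rho\to\infty$ and the functions $u_h$, with values $\pm1$, satisfy
\eqref{rule}, then $\overline u$ is a subsolution.
\end{prop}

We first show how they are used.

\begin{proof}[Proof of the sufficiency in part {\rm(i)} of the Theorem]
By \eqref{param} we have $\delta\rho\to\infty$. Proposition~\ref{balls} gives
$\overline u(\cdot,0)=-1$ in $\{g<0\}$. Hence $\overline u=-1$ in $\{u<0\}$, by
Propositions~\ref{sub} and~\ref{comp}. The same argument for $-u_h$, $-g$ and $-u$
gives $\underline u=1$ in $\{u>0\}$.
\end{proof}

Proposition~\ref{balls} is proved in Section~3. We turn to the second one.

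\begin{proof}[Proof of Proposition~\ref{sub}]
Let $\overline u-\phi$ have a local maximum at a point of $\R^N\times(0,\infty)$.
We move the origin of space and time to this point and assume $\phi(0,0)=0$. Put
$a=\phi_t(0,0)$. If $\overline u(0,0)=-1$, then $\overline u=-1$ nearby, so $\phi$
has a local minimum, $D\phi(0,0)=0$ and $a=0$. We may thus assume that
$\overline u(0,0)=1$. Then
\begin{equation}\label{contain}
\phi\geq0\quad\text{on }\{\overline u=1\}\text{ near the origin.}
\end{equation}

Suppose that $D\phi(0,0)=0$, $D^2\phi(0,0)=0$ and $a>0$. Let $\tau>0$ and
$r=(2\tau/c_1)^{1/2}$. We have $\phi(x,-\tau)=-a\tau+o(\tau)$ for $|x|\leq r$. If
$\tau$ is small, \eqref{contain} gives $\overline u=-1$ on
$\overline B_r\times\{-\tau\}$. By compactness, for small $h$, $u_h=-1$ in $B_r$ at
the time level nearest to $-\tau$. By Proposition~\ref{balls}, $u_h=-1$ in
$B_{r/2}$ during the following time interval of length $2\tau$. This contradicts
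$\overline u(0,0)=1$.

Suppose next that $D\phi(0,0)\ne0$. Multiplying $\phi$ by a positive constant,
which preserves \eqref{contain}, and choosing orthonormal coordinates
$x=(x',x_N)$, we may assume $D\phi(0,0)=e_N$. With $A_0=D^2_{x'}\phi(0,0)$, we
have to show that $a\leq C_J\tr A_0$.

Let $\gamma>0$ be such that $A=A_0+\gamma I$ is invertible, and set
\begin{equation}\label{psi}
\psi(x,t)=x_N+m(x',t),\qquad m(x',t)=\tfrac12Ax'\cdot x'+at+\gamma|t| .
\end{equation}
By Taylor's formula, near the origin and for some $C'=C'(\phi,\gamma)$,
\[
\phi(x,t)\leq x_N+C'x_N^2+m(x',t)-\tfrac\gamma4(|x'|^2+|t|).
\]
The function $x_N+C'x_N^2$ is increasing near $0$. Hence, where $\psi\leq0$, we have
$\phi\leq C'm^2-\frac\gamma4(|x'|^2+|t|)$, which is negative for small
$(x',t)\neq0$. If $(x',t)=0$ and $x_N<0$ is small, then again $\phi<0$. In view of
\eqref{contain}, there is a cylinder $U=\overline B_r\times[-r,r]$, lying after the
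initial time, such that
\begin{equation}\label{strict}
\overline u(0,0)=1\qquad\text{and}\qquad
\psi>0\ \text{ on }\big(\{\overline u=1\}\cap U\big)\setminus\{(0,0)\}.
\end{equation}
Proposition~\ref{cons} below yields $a-\gamma\leq C_J\tr A$, and we let
$\gamma\to0$.
\end{proof}

\section{The consistency}

The aim of this section is to prove:

\begin{prop}\label{cons}
Assume $\delta\rho\to\infty$. Let $\psi$ be given by \eqref{psi}, with $A$
symmetric and invertible. If \eqref{strict} holds, then $a-\gamma\leq C_J\tr A$.
\end{prop}

We begin with three lemmas about a single step. In them $y=(y',y_N)$ are the
coordinates in an arbitrary orthonormal frame, which need not be aligned with the
grid. In particular, the coordinates $(k',k_N)$ of $k\in\Z^N$ need not be integers.
Given a slope $q\in\R^{N-1}$ with $|q|\leq1$, we write
\[
s(y)=y_N+q\cdot y',\qquad
Q(L,b)=\{y\in\R^N:|y'|\leq L\sqrt h,\ |s(y)|\leq bh\},
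\]
and we let $n(L,b)\geq1$ be the number of points of $\Lambda$ in $Q(L,b)$. The
functions $v:\Lambda\to\{-1,1\}$ to be considered satisfy, for some $K>0$,
\begin{equation}\label{far}
s(y)\geq-K|y|^2\quad\text{whenever }v(y)=1\text{ and }|y|\geq\sqrt h .
\end{equation}
We denote by $\sgn$ the odd sign function, so that $\sgn0=0$.

The first lemma disposes of the tail of the kernel. Its constant does not depend
on the frame or on $q$.

\begin{lem}\label{tail}
If \eqref{far} holds, $0<\beta\leq K$ and $L\geq1$, then
\[
\sum_{\Lambda}w_hv\leq\sum_{|y|<L\sqrt h}w_h(y)\big(v(y)-\sgn s(y)\big)
+C\,\frac K\beta\,L^{1-\alpha}\,n(c_0,\beta).
\]
\end{lem}

\begin{proof}
Let $l\geq1$ and $b\geq\beta$. The set $Q(l,b)$ is covered by at most
$Cl^{N-1}b/\beta$ translates of $Q(c_0/2,\beta/2)$. The difference of two points of
$\Lambda$ in the same translate belongs to $\Lambda\cap Q(c_0,\beta)$. Therefore
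\begin{equation}\label{doubling}
n(l,b)\leq Cl^{N-1}(b/\beta)\,n(c_0,\beta).
\end{equation}

Since $w_h$ is even and summable, $\sum w_hv=\sum w_h(v-\sgn s)$. If
$|y|\geq L\sqrt h$ and $v(y)-\sgn s(y)>0$, then $v(y)=1$ and $s(y)\leq0$, so
$|s(y)|\leq K|y|^2$. Let $l=2^jL$ with $j\geq0$. The points of this kind with
$l\sqrt h\leq|y|<2l\sqrt h$ lie in $Q(2l,4Kl^2)$ and have weight at most
$C_0l^{-N-\alpha}$. By \eqref{doubling} they contribute at most
$Cl^{1-\alpha}(K/\beta)n(c_0,\beta)$. We sum over $j$, using $\alpha>1$.
\end{proof}

The second lemma is a crude estimate, valid for all slopes.

\begin{lem}\label{crude}
There is $C_1\geq1$ with the following property. Assume \eqref{far},
$0<\beta\leq K$, $\beta\sqrt h\leq c_0$ and $L^{\alpha-1}\geq C_1K/\beta$. If
$s(y)>\beta h$ whenever $v(y)=1$ and $|y|<L\sqrt h$, then $\sum_\Lambda w_hv<0$.
\end{lem}

\begin{proof}
For $|y|<L\sqrt h$ we have $v-\sgn s\leq0$. The points of $Q(c_0,\beta)$ satisfy
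$|y|\leq2|y'|+\beta h\leq3c_0\sqrt h<L\sqrt h$. By symmetry, at least half of the
points of $\Lambda\cap Q(c_0,\beta)$ have $s\geq0$, and at these $v-\sgn s\leq-1$.
Lemma~\ref{tail} and \eqref{lower} give
\[
\sum_\Lambda w_hv\leq\Big(-\frac{c_0}2+\frac C{C_1}\Big)n(c_0,\beta),
\]
which is negative if $C_1$ is large.
\end{proof}

This is enough to bound the speed of balls.

\begin{proof}[Proof of Proposition~\ref{balls}]
We may assume that the constant is $-1$. Let $L^{\alpha-1}=C_1$, $K=\beta=4/r$ and
$d=K(L^2+1)h$, with $h$ so small that $d\leq r/8$ and $\beta\sqrt h\leq c_0$.

Suppose that $u_h(\cdot,jh)=-1$ in $B_R(x_0)$, where $r/2\leq R\leq r$, and let
$x\in B_{R-d}(x_0)\cap\Lambda$. Choose a frame with $x-x_0=|x-x_0|e_N$, and take
$q=0$ and $v=u_h(x+\cdot,jh)$. The ball of radius $r/4$ centered at $x-(r/4-d)e_N$
lies in $B_R(x_0)$. Hence $v(y)=1$ implies $|y+(r/4-d)e_N|\geq r/4$, and so
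\[
y_N\geq d-K|y|^2 .
\]
Lemma~\ref{crude} and \eqref{rule} give $u_h(x,(j+1)h)=-1$. Thus the radius drops by
at most $d$ in each step, and the claim follows with $c_1=1/(8L^2+8)$.
\end{proof}

To recover the exact velocity we have to exclude some slopes.

\begin{defn}\label{res}
Given a frame and $M>0$, the slope $q$ is \emph{$M$-resonant} if there is
$k\in\Z^N\setminus\{0\}$ such that $|k'-k_Nq|\leq M/\rho$ and $|k_N|\leq M/\delta$.
\end{defn}

In the third lemma the frame, the slope and the function depend on $h$.

\begin{lem}\label{exact}
Let $M_h\to\infty$, and let $q_h\to0$ be slopes which are not $M_h$-resonant. Let
$B$ be a symmetric $(N-1)\times(N-1)$ matrix and $b>C_J\tr B$. Assume that the $v_h$
satisfy \eqref{far} with a fixed $K$ and that, for every $L$ and all $h$ small
enough depending on $L$,
\begin{equation}\label{near}
s(y)+\tfrac12By'\cdot y'\geq bh\quad\text{whenever }v_h(y)=1\text{ and }|y|<L\sqrt h.
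\end{equation}
Then $\sum_\Lambda w_hv_h<0$ for small $h$.
\end{lem}

\begin{proof}
We may assume $K\geq1$. The linear map $y\mapsto z=(y'/\sqrt h,s(y)/h)$ takes
$\Lambda$ to a lattice $\Gamma_h$, whose covolume we call $V_h$. Since
\[
k\cdot y/\ep=\rho(k'-k_Nq_h)\cdot z'+\delta k_Nz_N ,
\]
the dual lattice consists of the vectors $(\rho(k'-k_Nq_h),\delta k_N)$ with
$k\in\Z^N$. By assumption, the nonzero ones are longer than $M_h$. If $\pi_h(z)$
denotes a point of $\Gamma_h$ nearest to $z$, Proposition~\ref{transf} shows that
$\pi_h(z)\to z$ uniformly. Moreover, for every finitely supported function $G$ on
$\Gamma_h$,
\begin{equation}\label{riemann}
V_h\sum_{\Gamma_h}G=\int_{\R^N}G(\pi_h(z))\,dz .
\end{equation}
In particular, $V_hn(c_0,1)\leq C$ for small $h$.

Fix $L\geq1$, and let $\sign^*$ be $1$ on $[0,\infty)$ and $-1$ elsewhere. By
\eqref{near}, the first sum on the right in Lemma~\ref{tail} is at most
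$\sum_{\Gamma_h}G_h$, where
\[
G_h(z)=w_h(y)\mathbf 1_{\{|y|<L\sqrt h\}}
\big(\sign^*(z_N+\tfrac12Bz'\cdot z'-b)-\sgn z_N\big).
\]
The $G_h$ are uniformly bounded and vanish outside a fixed bounded set. Since
$y/\sqrt h=(z',\sqrt h\,z_N-q_h\cdot z')$, we have, for almost every $z$,
\[
G_h(\pi_h(z))\to J(z',0)\mathbf 1_{\{|z'|<L\}}
\big(\sign^*(z_N+\tfrac12Bz'\cdot z'-b)-\sgn z_N\big).
\]
We use \eqref{riemann} and dominated convergence, and integrate first in $z_N$.
Lemma~\ref{tail}, with $\beta=1$, then gives
\[
\limsup_{h\to0}V_h\sum_\Lambda w_hv_h\leq
\int_{|z'|<L}J(z',0)(Bz'\cdot z'-2b)\,dz'+CKL^{1-\alpha}.
\]
As $L\to\infty$, the right side tends to $2(C_J\tr B-b)\int J(z',0)\,dz'<0$.
\end{proof}

The remaining ingredient is the modification of the test function. It is the only
place where the condition $\ep=o(h^{3/4})$ is used.

\begin{lem}\label{corr}
Assume $\delta\rho\to\infty$ and set $M=(\delta\rho)^{1/10}$. Fix a frame, an
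invertible symmetric matrix $A$ and $\eta\in(0,1)$, and let
$f(x')=\frac12Ax'\cdot x'$. There are continuous functions $f_h$ on $\R^{N-1}$, with
$f_h-f\to0$ uniformly, which have the following property. If $\xi_h\to0$ along some
subsequence, then, along a further subsequence, there are $q_h\to0$ and
$\theta\in[\eta,1]$ such that $R_h(y')=f_h(\xi_h+y')-f_h(\xi_h)-q_h\cdot y'$
satisfies
\begin{align}
R_h(y')&\leq(|A|+1)|y'|^2&&\text{for all }y',\label{R1}\\
R_h(y')&\leq\tfrac12\theta Ay'\cdot y'+o(h)
&&\text{uniformly for }|y'|\leq L\sqrt h,\text{ for every }L,\label{R2}
\end{align}
and one of the following holds:

\noindent{\rm(a)} the $q_h$ are not $M$-resonant and $\theta\tr A\leq\tr A$;

\noindent{\rm(b)} $A$ is positive definite and $\theta=\eta$.
\end{lem}

We take the lemma for granted for the moment and finish the consistency.

\begin{proof}[Proof of Proposition~\ref{cons}]
Let $b=a-\gamma$ and suppose that $b>C_J\tr A$. Set $K=|A|+1+|b|+4/r$, where $r$ is
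the size of the cylinder $U$ in \eqref{strict}. If $A$ is positive definite, then
$b>0$. In this case we put $\beta=b/2$, choose $L$ with $L^{\alpha-1}=C_1K/\beta$,
and then $\eta\in(0,1)$ with $\eta|A|L^2\leq b/2$. Otherwise we put $\eta=1/2$.

With $f_h$ from Lemma~\ref{corr}, let
\[
\psi_h(x,t)=x_N+f_h(x')+at+\gamma|t| .
\]
Along a subsequence there are points of $\{u_h=1\}$ tending to the origin. Let
$(x_h,t_h)$ minimize $\psi_h$ over the finite set $\{u_h=1\}\cap U$. Since
$\psi_h\to\psi$ uniformly, each limit point of $(x_h,t_h)$ lies in
$\{\overline u=1\}\cap U\cap\{\psi\leq0\}$. By \eqref{strict}, $(x_h,t_h)\to(0,0)$.

Apply Lemma~\ref{corr} with $\xi_h=x_h'$, define $s$ with the slope $q_h$, and let
$v_h(y)=u_h(x_h+y,t_h-h)$ for $y\in\Lambda$. As $u_h(x_h,t_h)=1$, \eqref{rule} gives
\begin{equation}\label{nonneg}
\sum_\Lambda w_hv_h\geq0 .
\end{equation}
If $h$ is small, $v_h(y)=1$ and $|y|\leq r/2$, then
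$\psi_h(x_h+y,t_h-h)\geq\psi_h(x_h,t_h)$, and hence
\begin{equation}\label{touch}
s(y)+R_h(y')\geq bh .
\end{equation}
Together with \eqref{R1}, this proves \eqref{far} for $|y|\leq r/2$. For $|y|>r/2$,
\eqref{far} holds because $|s(y)|\leq2|y|\leq K|y|^2$.

In case (a), \eqref{R2} and \eqref{touch} give \eqref{near} with $B=\theta A$ and
with any number in $(C_J\tr A,b)$ in place of $b$. Then Lemma~\ref{exact} contradicts
\eqref{nonneg}. In case (b), if $v_h(y)=1$ and $|y|<L\sqrt h$, they give
\[
s(y)\geq bh-\tfrac12\eta|A|L^2h-o(h)\geq\tfrac34bh-o(h)>\beta h .
\]
Now Lemma~\ref{crude} contradicts \eqref{nonneg}.
\end{proof}

It remains to construct the functions $f_h$.

\begin{proof}[Proof of Lemma~\ref{corr}]
In this proof the constants may depend on $A$ and $\eta$. Note that $M\to\infty$ and
$\rho\geq M^5$, since $\delta\leq\rho$.

We first locate the resonant slopes. Let $\mathcal K$ be the finite, possibly empty,
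set of primitive vectors $k\in\Z^N$ with $|k'|\leq k_N\leq M/\delta$. For
$k\in\mathcal K$ we have $k_N\geq1/\sqrt2$, and we set
\[
p_k=k'/k_N,\qquad r_k=\frac{M}{\rho k_N}.
\]
Then
\begin{equation}\label{radii}
\sqrt h\leq r_k\leq\sqrt2\,M^{-4}.
\end{equation}
Let $q$ be $M$-resonant with $|q|\leq1/2$. The vector $k$ in Definition~\ref{res} may
be taken primitive and with $k_N\geq0$. For small $h$ we have $|k'|\leq k_N/2+1/4$.
Since $|k|\geq1$, this forces $k_N\geq1/2$, and then $|k'|\leq k_N$. Thus
\begin{equation}\label{cover}
|q-p_k|\leq r_k\quad\text{for some }k\in\mathcal K .
\end{equation}

Two different vectors $k,l\in\mathcal K$ are not parallel, so their Gram determinant
$|k\wedge l|^2$ is a positive integer. Therefore
\[
1\leq|k\wedge l|=k_Nl_N\,|(p_k,1)\wedge(p_l-p_k,0)|\leq\sqrt2\,k_Nl_N|p_k-p_l| ,
\]
and
\begin{equation}\label{sep}
|p_k-p_l|\geq\frac{\delta}{\sqrt2\,Mk_N}=\frac{\delta\rho}{\sqrt2\,M^2}\,r_k
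=\frac{M^8}{\sqrt2}\,r_k .
\end{equation}
The same holds with $r_l$, so the balls $B_{M^4r_k}(p_k)$ are pairwise disjoint for
small $h$. The balls
\[
D_k=B_{M^3r_k}(A^{-1}p_k)
\]
are mapped into them by $A$, and hence are pairwise disjoint as well. In $D_k$ we use
the variable $z=x'-A^{-1}p_k$, so that $Df=p_k+Az$.

We will change $f$ only in compact subsets of the $D_k$, and the slopes $q_h$ will
satisfy
\begin{equation}\label{qh}
q_h=A\xi_h\ \text{ if }\xi_h\notin\bigcup_kD_k,\qquad
|q_h-A\xi_h|\leq CM^3r_k\ \text{ if }\xi_h\in D_k .
\end{equation}
By \eqref{radii} this gives $q_h\to0$. In the first situation,
$|q_h-p_k|\geq cM^3r_k>r_k$ for all $k$, so $q_h$ is not $M$-resonant by
\eqref{cover}. In the second, $q_h\in B_{M^4r_k}(p_k)$, so $q_h$ is not $M$-resonant
as soon as
\begin{equation}\label{escape}
|q_h-p_k|>r_k .
\end{equation}

\emph{Case 1: $A$ has a negative eigenvalue.} Let $Ae=-\mu e$ with $\mu>0$ and
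$|e|=1$. Take $\zeta\in C_c^\infty(B_1)$ with $\zeta=1$ in $\overline B_{1/2}$, and set
\[
\varphi_h=2r_k\,(z\cdot e)\,\zeta\Big(\frac z{Mr_k}\Big)\ \text{ in }D_k,\qquad
\varphi_h=0\ \text{ elsewhere},\qquad f_h=f-|\varphi_h| .
\]
The function $\varphi_h$ is smooth, $|D^2\varphi_h|\leq C/M$ everywhere, and in $D_k$
we have $|D\varphi_h|\leq Cr_k$ and $|\varphi_h|\leq CMr_k^2$. In particular,
$f_h-f\to0$ uniformly.

Choose $\sigma=\pm1$ with $\sigma\varphi_h(\xi_h)=|\varphi_h(\xi_h)|$, and let
$q_h=A\xi_h-\sigma D\varphi_h(\xi_h)$. Then \eqref{qh} holds. We have
$f_h\leq f-\sigma\varphi_h$ everywhere, with equality at $\xi_h$, and the Hessian of
$f-\sigma\varphi_h$ is $A+O(1/M)$. This gives \eqref{R1} and \eqref{R2} with
$\theta=1$.

Let $\xi_h\in D_k$, with coordinate $z$. If $|z|\leq Mr_k/2$, then
$q_h-p_k=Az-2\sigma r_ke$ and $\sigma\,z\cdot e=|z\cdot e|$, so that
\[
\sigma(q_h-p_k)\cdot e=-\mu|z\cdot e|-2r_k\leq-2r_k .
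\]
If $|z|>Mr_k/2$, then $|q_h-p_k|\geq(cM-C)r_k$. In both cases \eqref{escape} holds for
small $h$, and we have (a).

\emph{Case 2: $A$ is positive definite.} Take a smooth $\chi:\R\to[\eta,1]$ with
$\chi=\eta$ on $(-\infty,2]$ and $\chi=1$ on $[5/2,\infty)$. In $D_k$ set
\[
\theta_h=\chi\Big(\frac{\log(|z|/r_k)}{\log M}\Big),\qquad
f_h=f-\tfrac12(1-\theta_h)Az\cdot z ,
\]
with $\theta_h=\eta$ at $z=0$. Elsewhere let $\theta_h=1$ and $f_h=f$. Both functions
are smooth, and $|f_h-f|\leq C/M^2$ by \eqref{radii}. Since
$|z||D\theta_h|+|z|^2|D^2\theta_h|\leq C/\log M$ in $D_k$, we find
\begin{equation}\label{flat}
\begin{aligned}
D^2f_h&=\theta_hA+O(1/\log M)&&\text{in }\R^{N-1},\\
Df_h&=p_k+\theta_hAz+O(|z|/\log M)&&\text{in }D_k .
\end{aligned}
\end{equation}

Let $q_h=Df_h(\xi_h)$, and pass to a subsequence along which
$\theta_h(\xi_h)\to\theta$. Then \eqref{qh} and \eqref{R1} follow from \eqref{flat}.
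Since $D\theta_h=0$ for $|z|\leq M^2r_k$, \eqref{radii} gives
$|D\theta_h|\leq C/(M^2\sqrt h)$ everywhere. Hence $\theta_h\to\theta$ uniformly in
$\overline B_{L\sqrt h}(\xi_h)$, and \eqref{R2} follows.

If, along a further subsequence, $\theta_h(\xi_h)=\eta$, we have (b). Otherwise, for
small $h$, whenever $\xi_h\in D_k$ its coordinate satisfies $|z|>M^2r_k$, and
\eqref{flat} gives $|q_h-p_k|\geq c|z|>r_k$. This is \eqref{escape}. Since
$\theta\leq1$ and $\tr A>0$, we have (a).
\end{proof}

\section{The pinning}

The remaining assertions follow from two propositions. The first bounds, for all
times, the distance that a front can travel.

\begin{prop}\label{pin}
There is $C_2>0$ such that the following holds for small $h$. Let $1\leq d\leq N$ and
$x\in\Lambda$. If $u_h(\cdot,0)$ is constant on
\[
\{y\in\Lambda:|y_i-x_i|\leq C_2\,\delta\rho^{d-1}\ \text{ for }i=1,\dots,d\},
\]
where the coordinates are those of the grid, then $u_h(x,nh)=u_h(x,0)$ for all $n$.
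\end{prop}

\begin{prop}\label{ext}
There is $T>0$, depending only on $N$ and $J$, with the following property. If
$\delta\rho^{N-1}\to\infty$ and $h$ is small, then
$\{u_h(\cdot,0)=1\}\subset\overline B_1$ implies $u_h(\cdot,nh)\equiv-1$ for $nh\geq T$.
\end{prop}

\begin{proof}[End of the proof of the Theorem]
If $\ep/h^{3/4}$ does not tend to $0$, then $\delta\rho$ is bounded along a
subsequence. For $R>0$, the function
\[
u(x,t)=\max\big\{R-(x_1^2+x_2^2+2C_Jt)^{1/2},-1\big\}
\]
solves \eqref{pde} with $g=u(\cdot,0)$, and $u(0,t)<0$ for large $t$. If $R$ is large,
Proposition~\ref{pin} with $d=2$ gives $u_h(0,nh)=1$ for all $n$ along the
subsequence. Hence \eqref{conv} fails, and the proof of (i) is complete.

If $\delta\rho^{N-1}\to0$, the scheme is pinned by Proposition~\ref{pin} with $d=N$.
Conversely, suppose that it is pinned and that $\delta\rho^{N-1}$ is bounded away
from $0$ along a subsequence. For $j\geq1$ take $g=\max\{1/j-|x|,-1\}$. There are
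$h_j\leq j^{-3}$ in the subsequence and $n_j$ such that $n_jh_j\geq T/j^2$ and
$u_{h_j}(0,n_jh_j)=1$. Dilate the $j$-th scheme by the factor $j$. The new time steps
$j^2h_j$ tend to $0$ and the new values of $\delta\rho^{N-1}$ tend to infinity. The
initial sets lie in $B_1$ and survive at least until time $T$, which contradicts
Proposition~\ref{ext}. In view of \eqref{param}, this proves (ii).
\end{proof}

\begin{proof}[Proof of the Corollary]
The median is taken over an odd number of points, so $\sign(U_h-\lambda)$ is the
function \eqref{scheme} with datum $g-\lambda$, for each $\lambda\in\R$. Thus
\eqref{conv} holds for all the data $g-\lambda$ exactly when the upper and lower
limits of $U_h$ both equal $u$. Since $\delta\rho=\ep\rho^3$, (i) follows from the
Theorem.

The upper bound in (ii) follows from Proposition~\ref{pin} with $d=N$, because
$\delta\rho^{N-1}/\ep=\rho^{N+1}$. If the lower bound failed, there would be surviving
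sets of diameter $D=o(\rho^{N+1})$ along a sequence $\rho\to\infty$. With
$1/\ep=\max\{D,\rho^2\}$ we would have $h=\rho^2\ep^2\to0$ and
$\delta\rho^{N-1}\to\infty$, against Proposition~\ref{ext}.
\end{proof}

For Proposition~\ref{pin} we use a weighted form of the familiar fact that a graph
contains a subgraph whose minimal degree is at least half of the average degree.

\begin{lem}\label{core}
Let $\omega:\Z^d\to[0,\infty)$ be even and summable, and let $\ell\geq1$ be an integer
such that
\begin{equation}\label{corecond}
\sum_k\omega(k)\min\{1,|k|_1/\ell\}<\omega(0),
\end{equation}
where $|k|_1=\sum_i|k_i|$. Then there is a nonempty $X\subset\{1,\dots,\ell\}^d$ such
that
\[
\sum_{y\in X}\omega(y-x)>\frac12\sum_k\omega(k)\quad\text{for all }x\in X .
\]
\end{lem}

\begin{proof}
We normalize $\sum\omega=1$. If there is no such $X$, we can remove the points of the
cube one at a time, in an order $x_1,x_2,\dots$ for which
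$\sum_{j\geq i}\omega(x_j-x_i)\leq1/2$ for every $i$. Then
\[
\sum_{i,j}\omega(x_j-x_i)=2\sum_i\sum_{j\geq i}\omega(x_j-x_i)-\ell^d\omega(0)
\leq\ell^d(1-\omega(0)).
\]
On the other hand, each $k$ occurs as a difference $x_j-x_i$ at least
$\ell^d(1-\min\{1,|k|_1/\ell\})$ times. This contradicts \eqref{corecond}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pin}]
For $k\in\Z^d$ let $\omega(k)=\sum_{l\in\Z^{N-d}}w_h(\ep(k,l))$. By \eqref{lower},
\eqref{kernel} and $\alpha>1$,
\[
\omega(0)\geq c\rho^{N-d},\qquad\sum_k\omega(k)|k|_1\leq C\rho^{N+1}.
\]
Hence \eqref{corecond} holds for some $\ell\leq C_2\rho^{d+1}$, and
$\ep\ell\leq C_2\delta\rho^{d-1}$. Let $X$ be given by Lemma~\ref{core}, and let
$Y\subset\Lambda$ be a translate of $\ep(X\times\Z^{N-d})$ which contains $x$. Seen
from any of its points, $Y$ carries more than half of the total weight. By
\eqref{rule}, if $u_h(\cdot,nh)$ is constant on $Y$, then $u_h(\cdot,(n+1)h)$ equals
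the same constant on $Y$. By assumption, $u_h(\cdot,0)$ is constant on $Y$.
\end{proof}

To prove Proposition~\ref{ext} we show that, in every step, the convex hull retreats
in a fixed proportion of all directions. A count of directions in a similar spirit is
used for planar grid peeling in \cite{HL}.

\begin{proof}[Proof of Proposition~\ref{ext}]
Let $E_n=\{u_h(\cdot,nh)=1\}$. If $x\in\Lambda\setminus\conv E_n$ and $E_n$ is finite,
there is a unit vector $\nu$ with $u_h(x+y,nh)\leq\sgn(y\cdot\nu)$ for all
$y\in\Lambda$. The inequality is strict at $y=0$, so $x\notin E_{n+1}$ by
\eqref{rule}. By induction,
\begin{equation}\label{hull}
E_{n+1}\subset\conv E_n\subset\overline B_1 .
\end{equation}
As long as $E_n\ne\emptyset$, let $H_n(\nu)=\max_{x\in E_n}x\cdot\nu$ for
$\nu\in S^{N-1}$. By \eqref{hull}, $H_n$ is nonincreasing in $n$. Since
$H_n(\nu)+H_n(-\nu)\geq0$, we also have $0\leq\int_{S^{N-1}}H_n\leq|S^{N-1}|$.

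Let $\mathcal R_n$ be the closed set of those $\nu\in S^{N-1}$ for which there is
$x=x(\nu)\in E_n$ with $E_n\subset\overline B_4(x-4\nu)$, that is,
\begin{equation}\label{round}
(\xi-x)\cdot\nu\leq-|\xi-x|^2/8\quad\text{for all }\xi\in\conv E_n .
\end{equation}
Adding two such inequalities gives $|x(\nu_1)-x(\nu_2)|\leq4|\nu_1-\nu_2|$. Let
$\Phi(\nu)$ be the point where the ray from $x(\nu)$ in the direction $-\nu$ meets
$\partial B_3$. It is a smooth function of $(x,\nu)\in\overline B_1\times S^{N-1}$, so
$\Phi:\mathcal R_n\to\partial B_3$ is Lipschitz with a universal constant. It is also
onto. Indeed, if $\xi\in\partial B_3$ and $x$ is a point of $E_n$ farthest from $\xi$,
then $|x-\xi|\leq4$, the direction $\nu$ of $x-\xi$ belongs to $\mathcal R_n$, and
$\Phi(\nu)=\xi$. It follows that
\begin{equation}\label{many}
|\mathcal R_n|\geq c_2=c_2(N)>0 .
\end{equation}

Next let $M=(\delta\rho^{N-1})^{1/(2N)}$, which tends to infinity. Let $\mathcal B$ be
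the set of $\nu$ such that the slope $0$ is $M$-resonant in a frame with $e_N=-\nu$.
For such $\nu$ there is $k\in\Z^N$ with $0<|k|\leq2M/\delta$ and
$|k-(k\cdot\nu)\nu|\leq M/\rho$. Hence
\begin{equation}\label{few}
|\mathcal B|\leq C\sum_{0<|k|\leq2M/\delta}\Big(\frac M{\rho|k|}\Big)^{N-1}
\leq\frac{CM^N}{\delta\rho^{N-1}}\to0 .
\end{equation}

We claim that, with $\kappa=C_J/32$ and for small $h$, independently of $n$ and $E_0$,
\begin{equation}\label{retreat}
H_{n+1}\leq H_n-\kappa h\quad\text{on }\mathcal R_n\setminus\mathcal B,
\quad\text{if }E_{n+1}\neq\emptyset .
\end{equation}
If not, then along a sequence $h\to0$ we find $E_0$, $n$,
$\nu\in\mathcal R_n\setminus\mathcal B$ and $\tilde x\in E_{n+1}$ with
$(\tilde x-x)\cdot\nu>-\kappa h$, where $x=x(\nu)$. By \eqref{hull} and \eqref{round},
$|\tilde x-x|^2\leq8\kappa h$. Let $v_h=u_h(\tilde x+\cdot,nh)$ and use a frame with
$e_N=-\nu$. If $v_h(y)=1$, then \eqref{round} gives
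\[
y_N\geq-\kappa h+\tfrac18|y+\tilde x-x|^2\geq-2\kappa h+\tfrac1{16}|y|^2 .
\]
So Lemma~\ref{exact} applies with $q_h=0$, $K=2\kappa$, $B=-I/8$ and
$b=-2\kappa>C_J\tr B$. It gives $\sum w_hv_h<0$, contrary to $\tilde x\in E_{n+1}$.

By \eqref{many}, \eqref{few} and \eqref{retreat}, $\int H_n$ decreases by at least
$c_2\kappa h/2$ in each step, as long as the sets are nonempty. The proposition follows
for any $T>2|S^{N-1}|/(c_2\kappa)$.
\end{proof}

We close by noting that the improvement over $\ep=o(h)$ is not available for the
fractional heat kernels of order $\alpha<1$. In \cite{CS} these have width
$h^{1/(1+\alpha)}$ and lead to a nonlocal motion, under which every slab disappears in
finite time. Sample such a kernel on $\Lambda$, suppose that
$\tilde\rho=h^{1/(1+\alpha)}/\ep\geq1$, and let $\omega$ be the one-dimensional
marginal of the weights, with total mass $1$. Then $\omega(0)\geq c/\tilde\rho$, and
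the sum in \eqref{corecond} is at most $C(\tilde\rho/\ell)^\alpha$. By
Lemma~\ref{core}, coordinate slabs wider than
$C\ep\tilde\rho^{\,1+1/\alpha}=C(h/\ep)^{1/\alpha}$ never disappear. Convergence for
all data therefore requires $\ep=o(h)$ in that case.

\begin{thebibliography}{GGOB}

\bibitem[Ba]{Ba} W. Banaszczyk, New bounds in some transference theorems in the
geometry of numbers, \emph{Math. Ann.} 296 (1993), 625--635.

\bibitem[BG]{BG} G. Barles and C. Georgelin, A simple proof of convergence for an
approximation scheme for computing motions by mean curvature, \emph{SIAM J. Numer.
Anal.} 32 (1995), 484--500.

\bibitem[BSS]{BSS} G. Barles, H. M. Soner and P. E. Souganidis, Front propagation and
phase field theory, \emph{SIAM J. Control Optim.} 31 (1993), 439--469.

\bibitem[BS]{BS} G. Barles and P. E. Souganidis, Convergence of approximation schemes
for fully nonlinear second order equations, \emph{Asymptotic Anal.} 4 (1991), 271--283.

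\bibitem[BGN]{BGN} A. Braides, M. S. Gelli and M. Novaga, Motion and pinning of
discrete interfaces, \emph{Arch. Ration. Mech. Anal.} 195 (2010), 469--498.

\bibitem[CS]{CS} L. A. Caffarelli and P. E. Souganidis, Convergence of nonlocal
threshold dynamics approximations to front propagation, \emph{Arch. Ration. Mech.
Anal.} 195 (2010), 1--23.

\bibitem[CDM]{CDM} A. Chambolle, D. De Gennaro and M. Morini, Elementary discrete
diffusion/redistancing schemes for the mean curvature flow, arXiv:2506.05946.

\bibitem[ERT]{ERT} S. Esedo\=glu, S. Ruuth and R. Tsai, Diffusion generated motion
using signed distance functions, \emph{J. Comput. Phys.} 229 (2010), 1017--1042.

\bibitem[E1]{E1} L. C. Evans, The perturbed test function method for viscosity
solutions of nonlinear PDE, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 111 (1989),
359--375.

\bibitem[E2]{E2} L. C. Evans, Convergence of an algorithm for mean curvature motion,
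\emph{Indiana Univ. Math. J.} 42 (1993), 533--557.

\bibitem[GGOB]{GGOB} Y. van Gennip, N. Guillen, B. Osting and A. L. Bertozzi, Mean
curvature, threshold dynamics, and phase field theory on finite graphs, \emph{Milan J.
Math.} 82 (2014), 3--65.

\bibitem[GGIS]{GGIS} Y. Giga, S. Goto, H. Ishii and M.-H. Sato, Comparison principle
and convexity preserving properties for singular degenerate parabolic equations on
unbounded domains, \emph{Indiana Univ. Math. J.} 40 (1991), 443--470.

\bibitem[GSS]{GSS} M. E. Gurtin, H. M. Soner and P. E. Souganidis, Anisotropic motion
of an interface relaxed by the formation of infinitesimal wrinkles, \emph{J.
Differential Equations} 119 (1995), 54--108.

\bibitem[HL]{HL} S. Har-Peled and B. Lidick\'y, Peeling the grid, \emph{SIAM J.
Discrete Math.} 27 (2013), 650--655.

\bibitem[I]{I} H. Ishii, Degenerate parabolic PDEs with discontinuities and generalized
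evolutions of surfaces, \emph{Adv. Differential Equations} 1 (1996), 51--72.

\bibitem[IPS]{IPS} H. Ishii, G. E. Pires and P. E. Souganidis, Threshold dynamics type
approximation schemes for propagating fronts, \emph{J. Math. Soc. Japan} 51 (1999),
267--308.

\bibitem[LL]{LL} T. Laux and J. Lelmi, Large data limit of the MBO scheme for data
clustering: convergence of the dynamics, \emph{J. Mach. Learn. Res.} 24 (2023).

\bibitem[MBO]{MBO} B. Merriman, J. Bence and S. Osher, Diffusion generated motion by
mean curvature, UCLA CAM Report 92-18, 1992.

\bibitem[MY]{MY} O. Misiats and N. K. Yip, Convergence of space-time discrete threshold
dynamics to anisotropic motion by mean curvature, \emph{Discrete Contin. Dyn. Syst.} 36
(2016), 6379--6411.

\bibitem[M]{M} P. S. Morfe, Homogenization of the Allen--Cahn equation with periodic
mobility, \emph{Calc. Var. Partial Differential Equations} 61 (2022).

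\bibitem[OS]{OS} M. Ohnuma and M.-H. Sato, Singular degenerate parabolic equations with
applications to geometric evolutions, \emph{Differential Integral Equations} 6 (1993),
1265--1280.

\bibitem[R]{R} S. J. Ruuth, Efficient algorithms for diffusion-generated motion by mean
curvature, \emph{J. Comput. Phys.} 144 (1998), 603--625.

\bibitem[UL]{UL} A. Ullrich and T. Laux, Median filter method for mean curvature flow
using a random Jacobi algorithm, arXiv:2410.07776.

\bibitem[Y]{Y} S. Yan, Sharp bounds for the layer number of integer grids,
arXiv:2607.24383.

\end{thebibliography}
\end{document}
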